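\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}

\begin{document}
\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{pr}{Proposition}
\newtheorem{co}{Corollary}

\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\calF{{\cal F}}
\def\e{\varepsilon}
\def\d{\delta}
\def\s{\sigma}
\def\t{\theta}
\def\g{\gamma}
\def\la{\lambda}
\def\one{{\bf 1}}
\def\pf{\noindent{\bf Proof: \ }}
\newcommand{\qed}{\hfill\vrule height6pt width6pt depth0pt}
\def\endpf{\qed\medskip}

\title{A Banach lattice whose well complemented finite dimensional subspaces are all Euclidean}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For each $1<p<\infty$ we perturb $L_p$ into a uniformly convex function space with the metric approximation property in which the distance from the range of a finite rank projection to Hilbert space is bounded in terms of the norm of the projection alone. In particular, no long basic sequence of non-negative functions in this space is well complemented.
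\end{abstract}

\section{Introduction}
In \cite{js}, Johnson and Schechtman answer a question of Powell and Spaeth \cite{ps} by building a Schauder basis for $L_1$ out of non-negative functions. The same is done for $L_2$ in \cite{fpt} and for every $L_p$, $1\le p<\infty$, in \cite{flt}. What remains of the problem concerns general Banach lattices (see \cite[Section 5]{fpt}). All three constructions draw on a supply of disjoint vectors that span well complemented subspaces. Atomic lattices, rearrangement invariant spaces and non-superreflexive lattices all have such a supply, and one would like to know which finite dimensional spaces a general lattice must contain as well complemented subspaces.

We show that there need not be any besides the Euclidean ones. For each $1<p<\infty$ we construct a uniformly convex Banach function space $X$ on $[0,1]$, not isomorphic to a Hilbert space, and a function $\Phi$ such that
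\begin{equation}\label{main}
d(PX,\ell_2^{\,{\rm rank}\,P})\le\Phi(\|P\|)\quad\text{for every finite rank projection $P$ on $X$.}
\end{equation}
The space $X$ has the metric approximation property, and it differs very little from $L_p$: any $n$ disjoint unit vectors in $X$ are equivalent to the unit vector basis of $\ell_p^n$ with a constant that tends to infinity as slowly as we wish. Section \ref{signs} contains the probabilistic part of the construction, Section \ref{space} the definition of $X$, and Section \ref{proj} the proof of (\ref{main}). In Section \ref{cons} we deduce that $X$ has a non-negative quasibasis but no complemented subspace with an infinite non-negative basis, and that every complemented subspace of $X$ with any basis at all is Hilbertian. We do not decide whether a lattice that does have a basis must have a non-negative one.

Pisier \cite{p2} constructed a space in which every projection of rank $n$ has norm at least $c\sqrt n$. This cannot happen in a uniformly convex space, which always contains uniformly complemented $\ell_2^n$'s \cite{ft,p1}. So (\ref{main}) is the strongest form that Pisier's phenomenon can take under uniform convexity. Other related examples are Szankowski's lattice without the approximation property \cite{sza}, Szarek's space with the bounded approximation property and no basis \cite{szr}, and Read's space with the bounded approximation property and no finite dimensional decomposition (see \cite{ca}). Those examples forbid certain approximations of the identity, while (\ref{main}) restricts every single finite rank projection.

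Defining a lattice through a non-linear, almost local map on densities is an idea from Kalton's theory of centralizers \cite{ka}. The map used here is built from F\"ollmer's drift \cite{fo}, somewhat in the spirit of the fixed point free Lipschitz maps of Benyamini and Sternfeld \cite{bs}. Lemma \ref{improve} is related to the work of Casazza and Kalton \cite{ck} on lattices without complemented disjoint $\ell_2^n$'s. Slow departure from a classical space is used to obtain approximation properties in \cite{jsz}.

Our references are \cite{lt1,lt2} for Banach spaces and \cite{ry} for stochastic calculus. Scalars are real, $1<p<\infty$ is fixed, and $1/p+1/p'=1$. It is convenient to replace $[0,1]$ by the isomorphic probability space $(\Omega,\mu)$ generated by a sequence $\beta=(\beta^1,\beta^2,\dots)$ of independent Brownian motions on $[0,1]$, with filtration $(\calF_t)$. For $f\in L_1^+$ we write $f(A)=\int_Af\,d\mu$.

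\section{Slowly varying signs that are never constant}\label{signs}

We attach to every set $A$ a long list of approximate signs on $A$. The list hardly changes when the measure of $A$ is increased by a bounded factor, yet on a small set $A$ it looks like a list of independent signs. It is read off from the last stretch of the martingale $\mu(A|\calF_t)$.

\begin{lm}\label{sets}
For every $\e>0$ there are $\d>0$, an integer $H$ with $2^{-H}\le\e\d$, an increasing map $B\mapsto B^\sharp$ on measurable sets with $\mu(B^\sharp)\le\mu(B)/\d$, and functions $v_k(A):A\to[-1,1]$, $k\in\Z$, such that
\[
v_k(\Omega)=0,\qquad v_{k+H}(A)=-v_k(A),\qquad |v_{k+1}(A)-v_k(A)|\le\e,
\]
and the following hold.
\begin{itemize}
\item[(a)] $\int_A|v_k(A)-v_k(A\cup B)|\le\e\mu(A\cup B)$.
\item[(b)] $\int_{A\setminus B^\sharp}|v_k(A)-v_k(A\cup B)|\le\e\mu(A)$.
\item[(c)] If $\mu(A)\le\d$ and $|\varphi|\le1$, then
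\[
\frac1H\sum_{k=1}^H\Big(\Big|\int_A\varphi v_k(A)\Big|+\int_A(1-|v_k(A)|)\Big)\le\e\mu(A).
\]
\end{itemize}
\end{lm}
\pf
Let $\tau$ be a large integer. Below, $o(1)$ refers to $\tau\to\infty$ and is uniform in the sets. For $\mu(A)>0$ write
\[
M_t=\mu(A|\calF_t)=\mu(A)+\int_0^tM\langle b,d\beta\rangle,\qquad Y_t=-\log M_t,
\]
where $b$ is a predictable $\ell_2$-valued process that vanishes when $M=0$. Let $Q=\mu(\,\cdot\,|A)$. Under $Q$ the process $M$ stays away from zero and ends at $1$. By Girsanov's theorem, $\tilde\beta=\beta-\int b\,dt$ is a sequence of independent $Q$-Brownian motions, and
\begin{equation}\label{dY}
dY=-\langle b,d\tilde\beta\rangle-\tfrac12|b|^2dt.
\end{equation}
For a stopping time $T$ put $\|b\|_T^2=\int_T^1|b|^2dt$. Since a non-negative local martingale is a supermartingale, (\ref{dY}) gives
\begin{equation}\label{energy}
\E_Q(\|b\|_T^2\,|\,\calF_T)\le2Y_T.
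\end{equation}

For $y\ge0$ let $\psi(y)=(1-y)_+$ and $\kappa(y)=\min\{1,(3-y)_+\}$, and let $h$ be the nearest point map from the line onto $[-1,1]$. Put $L=\tau^2$ and fix isometries $S_0,\dots,S_{L-1}$ of $\ell_2$ into itself with mutually orthogonal ranges. Define
\[
\t=\tau^{-1/2}\psi(Y/\tau)\,b,\qquad g_s=\int_0^1\langle S_s\t,d\beta\rangle,\qquad
e_s^2=\int_0^1\kappa(Y/\tau)^2|S_s^*b|^2dt,
\]
\[
u_s(A)=\kappa(\tau^{-1/4}e_s)\,h(\tau^{1/8}g_s)\quad\text{on }A.
\]
Extend this to $s\in\Z$ by $u_{s+L}=-u_s$, and set
\[
v_k(A)=\min\{1,\tau^{-1}{\rm dist}(k,\tau^2\Z)\}\,u_{\lfloor k/\tau^2\rfloor}(A),\qquad H=\tau^4,
\]
\[
\d=\tfrac12e^{-3\tau},\qquad B^\sharp=\{\sup_t\mu(B|\calF_t)\ge\d\}.
\]
The bound on $\mu(B^\sharp)$ is Doob's inequality, and the other assertions preceding (a) are clear for large $\tau$.

For (a) and (b), mark with a prime the objects associated with $A'=A\cup B$. Let $T$ be the first time that $M'\ge e^{-3\tau}$ (and $T=1$ if there is none), and let $R=M'/M\ge1$. We claim that
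\begin{equation}\label{stable}
\int_{A\cap\{R_T\le\tau\}}|u_s(A)-u_s(A')|=o(1)\mu(A).
\end{equation}
Under $Q$ we have $d\log R=\langle b'-b,d\tilde\beta\rangle-\frac12|b'-b|^2dt$. Thus $R$ is a supermartingale and $\E_Q(\|b-b'\|_T^2|\calF_T)\le2\log R_T$. Also $Y_T\le3\tau+\log R_T$. Hence on $\{R_T\le\tau\}$, outside a set of $Q$-measure $o(1)$,
\[
0\le Y-Y'\le2\log\tau\ \text{ on }[T,1],\qquad\|b-b'\|_T\le\log\tau,\qquad\|b\|_T\le\tau^{3/4}.
\]
The integrands defining $g_s,g_s',e_s,e_s'$ vanish before time $T$, and $\psi$ and $\kappa$ are $1$-Lipschitz. Therefore, on the same event,
\[
\|\t-\t'\|_0\le2\tau^{-1/2}\log\tau,\qquad|e_s-e_s'|\le2\log\tau .
\]
Now
\[
g_s-g_s'=\int_0^1\langle S_s(\t-\t'),d\tilde\beta\rangle+\int_0^1\langle\t-\t',S_s^*b\rangle\,dt .
\]
By stopping and Chebyshev's inequality, the first term is at most $\tau^{-1/4}$ in modulus outside a further set of $Q$-measure $o(1)$. At times when $\t\ne\t'$ we have $Y'<\tau$, hence $Y\le2\tau$ and $\kappa(Y/\tau)=1$. So the second term is at most $\|\t-\t'\|_0\,e_s$ in modulus, which is at most $6\tau^{-1/4}\log\tau$ wherever $\kappa(\tau^{-1/4}e_s)\ne0$. Altogether
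$|u_s(A)-u_s(A')|\le2\tau^{-1/4}\log\tau+7\tau^{-1/8}\log\tau$
off the exceptional sets, and (\ref{stable}) follows.

Part (a) follows from (\ref{stable}) because
$\mu(A\cap\{R_T>\tau\})=\int_{\{R_T>\tau\}}M_T\le\mu(A')/\tau$.
Part (b) follows because on $A\setminus B^\sharp$ we have $M_T'-M_T<\d\le M_T'/2$, and so $R_T\le2$.

For (c), let $T$ be the first time that $Y=3\tau$, so that $\E_Q\|b\|_T^2\le6\tau$ by (\ref{energy}). Put $V=\|\t\|_0^2$. It\^o's formula for $\psi(Y/\tau)^3$, which runs from $0$ to $1$, reads
\[
1=\frac3\tau\int_T^1\psi(Y/\tau)^2\langle b,d\tilde\beta\rangle+\frac32V+\frac3{\tau^2}\int_T^1\psi(Y/\tau)|b|^2dt .
\]
Hence $\E_Q|V-2/3|=o(1)$. The $Q$-martingales $\int\langle S_s\t,d\tilde\beta\rangle$, $0\le s<L$, are mutually orthogonal and have the same quadratic variation. By Knight's theorem their final values are $\g_s(V)$, where the $\g_s$ are independent Brownian motions on an extension of the probability space. Moreover,
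\[
|g_s-\g_s(V)|\le V^{1/2}e_s,\qquad\frac1L\sum_s\E_Qe_s^2\le\frac1L\E_Q\|b\|_T^2\le\frac6\tau .
\]
It follows that $L^{-1}\sum_s\E_Q|u_s(A)-r_s|=o(1)$, where $r_s={\rm sign}\,\g_s(2/3)$. The $r_s$ are independent symmetric signs, so $L^{-1}\sum_s|\E_Q\varphi r_s|\le L^{-1/2}$ by Bessel's inequality. Since $v_k=u_{\lfloor k/\tau^2\rfloor}$ for all but a proportion $o(1)$ of the $k$'s, we get (c).
\endpf

Next we pass from sets to densities. Call finitely many disjoint sets $B_i$ an {\em $N$-partition} for $f\in L_1^+$ if $f$ vanishes off their union and $f(B_i)\le1/N$ for all $i$. In a {\em random $n$-colouring} the $B_i$ receive independent, uniformly distributed colours from $\{1,\dots,n\}$. We then write $C_j$ for the union of the sets of colour $j$, and $f^{(j)}=nf\one_{C_j}$.

\begin{pr}\label{dens}
For every $\e>0$ there are integers $H$ and $N$ and a map $w$ from $L_1^+$ to the functions with values in $[-1,1]$, with $w(\one)=0$ and $w(f)=0$ on $\{f=0\}$, such that
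\begin{equation}\label{slow}
\int f^{1/p}g^{1/p'}|w(f)-w(g)|\le\e(\|f\|_1+\|g\|_1),\qquad f,g\in L_1^+.
\end{equation}
Moreover, let $\|f\|_1\le1$, let $\{B_i\}$ be an $N$-partition for $f$, and put $\s_l=\sum_iw(2^lf\one_{B_i})$. Then $\s_{l+H}=-\s_l$, and
\begin{itemize}
\item[(a)] if $|\varphi|\le1$, the average over $H\le l<3H$ of
\[
\sum_i\Big|\int_{B_i}\varphi\s_lf\Big|+\int(1-|\s_l|)f
\]
is at most $\e$;
\item[(b)] if $H\le l<3H$, a random $2^l$-colouring satisfies
\[
\E\sum_j\int_{C_j}|w(f^{(j)})-\s_l|f\le\e,\qquad{\rm Prob}(\max_j\|f^{(j)}\|_1>2)\le\e .
\]
\end{itemize}
\end{pr}
\pf
Apply Lemma \ref{sets} with a small $\e'$. Let $\Lambda_k(f)=\{2^k\le f<2^{k+1}\}$, and define $w(f)=v_k(\Lambda_k(f))$ on $\Lambda_k(f)$.

Fix an integer $d$ and consider $A=\Lambda_k(f)$ and $A'=\Lambda_{k'}(g)$. If $|k-k'|>d$, then $f^{1/p}g^{1/p'}\le2^{-d/\max\{p,p'\}}(f+g)$ on $A\cap A'$. If $|k-k'|\le d$, then $f^{1/p}g^{1/p'}\le2^{d+1}2^{\min\{k,k'\}}$ there, and comparing both sets with $A\cup A'$ gives
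\[
\int_{A\cap A'}|v_k(A)-v_{k'}(A')|\le(d+2)\e'(\mu(A)+\mu(A')).
\]
Summing over $k$ and $k'$, we get (\ref{slow}) if first $d$ is large and then $\e'$ is small.

On $A_{ik}=B_i\cap\Lambda_k(f)$ we have $\s_l=v_{k+l}(A_{ik})$. For the $i$ with $\mu(B_i)\le\d$, apply Lemma \ref{sets}(c) to $A_{ik}$ and $2^{-k-1}\varphi f\one_{A_{ik}}$. There are at most $1/\d$ other indices $i$. So the average in (a) is at most $2\e'+2/(\d N)$.

For (b), let $j$ be the colour of $B_i$. On $A_{ik}$ we have $w(f^{(j)})=v_{k+l}(A_{ik}\cup B)$, where $B=(C_j\setminus B_i)\cap\Lambda_k(f)$. This random set has the same distribution as $(C_1\setminus B_i)\cap\Lambda_k(f)$, which is contained in $C_1\cap\Lambda_k(f)$. By Lemma \ref{sets}(b), the expectation in (b) is at most
\[
\sum_k2^{k+1}\Big(\e'\mu(\Lambda_k(f))+2\E\mu\big((C_1\cap\Lambda_k(f))^\sharp\big)\Big)\le2\e'+4\cdot2^{-l}/\d\le6\e' .
\]
Finally, $\|f^{(j)}\|_1$ has mean at most $1$ and variance at most $2^l/N$, so the probability in (b) is at most $4^{3H}/N$. It remains to take $N$ large.
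\endpf

\section{A function space close to $L_p$}\label{space}

Put $a_m=m!$ and $s_m=a_1+\dots+a_m$. We choose numbers $\e_m>0$ inductively, let $w_m$, $H_m$, $N_m$ be given by Proposition \ref{dens} for $\e=\e_m$, and write $\d_m=\sum_{k>m}a_k\e_k$. We require that
\begin{equation}\label{param}
2a_me^{4s_m}\e_m\le2^{-m},\qquad\d_m\le8^{-H_m}.
\end{equation}
Two more upper bounds on $\d_m$, determined once $w_1,\dots,w_m$ are chosen, will be imposed in the proof of Theorem \ref{close}. Set
\[
W(f)=\sum_{m=1}^\infty a_mw_m(f),\qquad x_f=f^{1/p}e^{-W(f)},\qquad y_f=f^{1/p'}e^{W(f)} .
\]
The series converges almost everywhere by (\ref{slow}) with $g=\one$. Telescoping gives
\[
|e^{2W(g)-2W(f)}-1|\le\sum_m2a_me^{4s_m}|w_m(g)-w_m(f)|,
\]
so that, by (\ref{slow}) and (\ref{param}),
\begin{equation}\label{six}
\int f^{1/p}g^{1/p'}e^{2W(g)-2W(f)}\le6\qquad\text{if }\|f\|_1,\|g\|_1\le2 .
\end{equation}
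Let $Z$ be the function space with norm
\[
\|z\|_Z=\sup\Big\{\int|z|g^{1/p'}e^{2W(g)}:\ g\ge0,\ \|g\|_1\le2\Big\}.
\]
Then $L_\infty\subset Z\subset L_1$. Our space is the Calder\'on product $X=Z^{1/2}L_p^{1/2}$, with norm
\[
\|x\|=\inf\{(\|z\|_Z\|u\|_p)^{1/2}:\ x^2\le zu\}.
\]

By H\"older's inequality, $X$ is $2p/(p+1)$-convex and $2p$-concave with constants one. Hence $X$ is uniformly convex \cite[Theorem 1.f.1]{lt2}, $X^*$ is a function space, and both $X$ and $X^*$ are $q$-concave with constant one for $q=2\max\{p,p'\}$. From (\ref{six}) and the Cauchy--Schwarz inequality we get
\begin{equation}\label{frames}
\|x_f\|_X\le4,\qquad\|y_f\|_{X^*}\le4\qquad\text{if }\|f\|_1\le2 .
\end{equation}
In the same way, $\|\one_B\|\le4\mu(B)^{1/q}$ and $\|\cdot\|_1\le4\|\cdot\|$ in both $X$ and $X^*$. All of this is symmetric under the interchange of $(X,p,W)$ with $(X^*,p',-W)$.

Suppose that $x\in X$ and $y\in X^*$ have norm at most one, and let $f=|xy|$. On $\{f>0\}$ put $\rho=|x|/x_f=y_f/|y|$. By (\ref{frames}),
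\begin{equation}\label{rho}
\int\rho f\le4,\qquad\int\rho^{-1}f\le4 .
\end{equation}
Call $(x,y)$ a {\em norming pair} if $\|x\|=\|y\|=\int xy=1$; then $f=xy$ is a probability density. For such a pair, $q$-concavity gives $\|x\one_B\|^q\le1-(1-f(B))^q$, and likewise for $y$. Thus
\begin{equation}\label{tight}
\|x\one_B\|^q\le qf(B),\qquad\|y\one_B\|^q\le qf(B).
\end{equation}
Also, by (\ref{rho}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{lower}
\int_G|x|y_f\ge1/16\qquad\text{if }f(G)\ge1/2 .
\end{equation}

The next proposition describes how $W(f)$ responds when $f$ is thinned at random. It is the only property of $W$ besides (\ref{frames}) that is used in Section \ref{proj}.

\begin{pr}\label{thin}
For every $\eta>0$ there are $a\ge\eta^{-2}$ and integers $N$ and $n_0$ with the following property. Let $\|f\|_1\le1$ and let $\{B_i\}$ be an $N$-partition for $f$. Then there are a function $w_0$ with $|w_0|\le1$ and a non-empty finite list $\Sigma$ of $\pm1$-valued functions, invariant under $\s\mapsto-\s$, such that
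\begin{itemize}
\item[(i)] if $|\varphi|\le1$, the average over $\s\in\Sigma$ of $\sum_i|\int_{B_i}\varphi\s f|$ is at most $\eta$;
\item[(ii)] for each $\s\in\Sigma$ there is $n\le n_0$ such that, with probability at least $1/2$, a random $n$-colouring satisfies $\max_j\|f^{(j)}\|_1\le2$ and
\[
|W(f^{(j)})-W(f)-a(\s-w_0)|\le\eta a\quad\text{on }G\cap C_j,\ 1\le j\le n,
\]
for some set $G$ with $f(\Omega\setminus G)\le\eta$.
\end{itemize}
\end{pr}
\pf
Take $m$ large and put $a=a_m$, $N=N_m$, $n_0=8^{H_m}$ and $w_0=w_m(f)$. Let $\s_l$, $H_m\le l<3H_m$, be the functions that Proposition \ref{dens} associates with $w_m$. Keep those for which $\int(1-|\s_l|)f\le\sqrt{\e_m}$; they form a proportion at least $1-\sqrt{\e_m}$. Let $\Sigma$ consist of their signs, with opposite conventions at zero for $l$ and $l+H_m$. Then (i) follows from Proposition \ref{dens}(a).

Let $\s$ be the sign of $\s_l$ and let $n=2^l$. On $C_j$ the function $|a^{-1}(W(f^{(j)})-W(f))-(\s-w_0)|$ is at most
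\[
\frac{2s_{m-1}}{a_m}+|w_m(f^{(j)})-\s|+\frac1{a_m}\sum_{k>m}a_k|w_k(f^{(j)})-w_k(f)| .
\]
Integrate against $f$ over $C_j$, sum over $j$, and take expectations. Since $f\le f^{1/p}(f^{(j)})^{1/p'}$ on $C_j$, Proposition \ref{dens} bounds the result by
$4/m+\e_m+\sqrt{\e_m}+2n_0\d_m/a_m$.
By (\ref{param}) this tends to zero as $m\to\infty$. Now (ii) follows from Markov's inequality and Proposition \ref{dens}(b).
\endpf

\begin{thm}\label{close}
Let $D_n\to\infty$. If the $\e_m$ decrease fast enough, then $X$ has the metric approximation property and, for all large $n$, any $n$ disjoint unit vectors $x_i$ in $X$ satisfy
\[
D_n^{-1}\Big(\sum|t_i|^p\Big)^{1/p}\le\Big\|\sum t_ix_i\Big\|\le D_n\Big(\sum|t_i|^p\Big)^{1/p}
\]
for all scalars $t_i$.
\end{thm}
\pf
We begin with the inequalities. Suppose that $n\d_m\le1/8$, $t_i\ge0$ and $\sum t_i^p=1$. Let $(x_i,y_i)$ be norming pairs, and put $f_i=x_iy_i$ and $g=\sum t_i^pf_i$. If $t_i^p\ge1/(2n)$, then $f_i\le2nf_i^{1/p}g^{1/p'}$, so (\ref{slow}) gives
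\[
\int f_i\sum_{k>m}a_k|w_k(g)-w_k(f_i)|\le4n\d_m\le1/2 .
\]
Hence $|W(g)-W(f_i)|\le2s_m+1$ on a set of $f_i$-measure at least $1/2$. By (\ref{lower}), $\int|x_i|y_g\ge t_i^{p-1}e^{-2s_m-1}/16$. The indices considered carry at least half of $\sum t_i^p$, so (\ref{frames}) yields $\|\sum t_ix_i\|\ge(350e^{2s_m})^{-1}$. The same argument in $X^*$ gives, by duality, the upper estimate with constant $350e^{2s_m}$. Choose $n_1<n_2<\dots$ with $D_n\ge350e^{2s_m}$ for $n\ge n_m$. It is then enough to require $\d_m\le1/(8n_{m+1})$.

For the approximation property, let $X_m$ be the space obtained by using $\sum_{k\le m}a_kw_k$ in place of $W$. The estimates (\ref{frames})--(\ref{lower}) and the bounds on $\|\one_B\|$ and $\|\cdot\|_1$ hold for it as well, and it is just $L_p$ with an equivalent norm. By Grothendieck's theorem \cite[Theorem 1.e.15]{lt1}, a separable reflexive space with the approximation property has the metric approximation property. Let $z_1,z_2,\dots$ be the indicators of the sets in a countable algebra that generates the measurable sets; their span is dense in $X$. Choose a finite rank operator $T_m$ on $X_m$ with $\|T_m\|\le2$ and $\|T_mz_j-z_j\|\le1/m$ for $j\le m$. After a small perturbation, the ranges of $T_m$ and $T_m^*$, together with $z_1,\dots,z_m$, lie in a finite dimensional space $F_m\subset L_\infty$.

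We claim that, if $\d_m$ is small enough, the norms of $X$ and $X_m$ are within a factor $175$ of each other on $F_m$, and so are the norms of their duals. Let $V,V'$ be $X,X_m$ in either order, let $x\in F_m$, and let $(x,y)$ be a norming pair for $V$, with $f=xy$. By (\ref{slow}) with $g=\one$, the set
\[
B=\Big\{f\ge1/4,\ \sum_{k>m}a_k|w_k(f)|>1\Big\}
\]
has $\mu(B)\le8\d_m$. Now $f(B)\le\|x\one_B\|_V\le4\|x\|_\infty\mu(B)^{1/q}$, and $\|x\|_\infty$ is bounded by a constant depending only on $F_m$. So $f(B)\le1/4$ if $\d_m$ is small. On $G=\{f\ge1/4\}\setminus B$ the two versions of $y_f$ agree within a factor $e$, and $f(G)\ge1/2$. By (\ref{lower}) and (\ref{frames}), $\|x\|_{V'}\ge1/(64e)$. The dual case is symmetric, and the claim is proved.

For $x\in X$ the claim gives
\[
\|T_mx\|_X\le175\sup_{\|y\|_{X_m^*}\le1}\int x\,T_m^*y\le2\cdot175^2\|x\|_X,
\]
and it also gives $T_mz_j\to z_j$ in $X$. Thus $X$ has the bounded approximation property, and Grothendieck's theorem applies again.
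\endpf

\section{Projections of finite rank}\label{proj}
This section is devoted to the following result.

\begin{thm}\label{euclid}
For every $\la\ge1$ there are $\eta(\la)>0$ and $\Phi(\la)<\infty$ such that the range $E$ of any finite rank projection $P$ on $X$ with $\|P\|\le\la$ has the following properties.
\begin{itemize}
\item[(a)] There is $y\ge0$ in the unit ball of $X^*$ with $\int|e|y\ge\eta(\la)\|e\|$ for all $e\in E$.
\item[(b)] $d(E,\ell_2^{\dim E})\le\Phi(\la)$.
\end{itemize}
\end{thm}

We outline the argument before giving the details. Suppose that $E$ contains many almost disjoint vectors. Proposition \ref{thin} forces the block diagonal part of $P$ almost to commute with a great many signs. So each of the vectors can be cut into $2^k$ pieces, for any fixed $k$, and the pieces are still almost disjoint vectors of $E$ in a weak sense. A random selection, which reduces their number by a factor independent of $k$, restores the strong sense. Repeating the two steps contradicts $\dim E<\infty$.

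Let $E^*$ denote the range of $P^*$. For a finite family in $X$ or $X^*$ put $\|(h_i)\|=\|(\sum h_i^2)^{1/2}\|$. By Krivine's form of Grothendieck's inequality \cite[Theorem 1.f.14]{lt2}, $\|(Ph_i)\|\le2\la\|(h_i)\|$, and similarly for $P^*$. A {\em $(c,N)$-system} for $P$ consists of finitely many $h_i\in E$, $h_i^*\in E^*$ and disjoint sets $A_i$ such that
\[
\|(h_i)\|\le1,\qquad\|(h_i^*)\|\le1,\qquad m_i:=\int_{A_i}|h_ih_i^*|\le\frac1N,\qquad\sum_im_i\ge c .
\]

For fixed $P$ and $c>0$ there is no $(c,N)$-system once $N$ is large. Indeed, the unit balls of $E$ and $E^*$ are order bounded, say by $u$ and $u^*$, so $m_i\le\|h_i\|\|h_i^*\|\int_{A_i}uu^*$. On $E$ and $E^*$ the norms are equivalent to the $L_1$ norm, so $\sum\|h_i\|^2$ and $\sum\|h_i^*\|^2$ are bounded in terms of $P$. Hence
\begin{equation}\label{finite}
c\le N^{-1/2}\sum_i m_i^{1/2}\le C(P)N^{-1/2}.
\end{equation}

The first lemma says that long disjoint families cannot behave like $\ell_2$ in $X$ and in $X^*$ at the same time.

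\begin{lm}\label{noneuclid}
Given $c,M>0$ there are $N$ and $n_0$ with the following property. Let $x\in X$ and $y\in X^*$ have norm at most one, let $f=|xy|$ satisfy $\|f\|_1\ge c$, and let $\{B_i\}$ be an $N$-partition for $f$. Then for some $n\le n_0$ a random $n$-colouring satisfies
$\sqrt n\,\E(\|x\one_{C_1}\|+\|y\one_{C_1}\|)\ge M$.
\end{lm}
\pf
Apply Proposition \ref{thin} with a small $\eta$, and suppose that the conclusion fails. For each $\s\in\Sigma$, Markov's inequality lets us fix a colouring as in (ii) for which the average over $j$ of $\sqrt n(\|x\one_{C_j}\|+\|y\one_{C_j}\|)$ is at most $3M$. On $C_j\cap\{f>0\}$ put $\rho_\s=\sqrt n|x|/x_{f^{(j)}}$. There we have $\rho_\s f^{(j)}=\sqrt n|x|y_{f^{(j)}}$ and $\rho_\s^{-1}f^{(j)}=\sqrt n|y|x_{f^{(j)}}$. So (\ref{frames}) gives
\[
\int|\log\rho_\s|f\le\int(\rho_\s+\rho_\s^{-1})f\le12M .
\]
Outside a set of $f$-measure $2\eta$, the function $\log\rho_\s-\log\rho_{-\s}$ is within $2\eta a$ of $t+2a\s$ for some constant $t$. By (i) we can choose $\s$ so that both sets $\{\s=\pm1\}$ have $f$-measure at least $(c-\eta)/2$. On one of them $|t+2a\s|\ge2a$. Thus $24M\ge a((c-\eta)/2-2\eta)$, which is false for small $\eta$.
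\endpf

Say that $P$ is {\em $(\e,N)$-local} if, for $T=P$ or for $T=P^*$, there are finitely many disjoint sets $B_i$ and a norming pair $(x,y)$, with $x$ in the space on which $T$ acts, such that
\begin{itemize}
\item the operator $D=\sum_i\one_{B_i}T\one_{B_i}$ satisfies $\|Dx-x\|\le\e$;
\item for $f=xy$, the sets $B_i$ with $f(B_i)\le1/N$ have total $f$-measure at least $3/4$.
\end{itemize}
Averaging over signs shows that $\|D\|\le\la$.

\begin{lm}\label{improve}
Given $\la$, $c$ and $\e$ there is $K$ such that, if $P$ has a $(c,N)$-system with $N\ge K$, then $P$ is $(\e,N/K)$-local.
\end{lm}
\pf
Take a maximal set $I_0$ of indices with $\|(h_i)_{i\in I_0}\|^q\ge4|I_0|/(cN)$. Then $|I_0|\le cN/4$. Since $q\ge2$, $q$-concavity makes $I\mapsto\|(h_i)_{i\in I}\|^q$ superadditive. So after discarding $I_0$ we have
\begin{equation}\label{spread}
\|(h_i)_{i\in I}\|^q\le4|I|/(cN)\qquad\text{for all }I.
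\end{equation}
Do the same for the $h_i^*$. What is left is a $(c/2,N)$-system.

Let $\g=\min\{1/2,\e/(4\la)\}$ and choose $\kappa\ge1$ with $4\kappa^{-1/q}\le\g/2$. The number $M$ is chosen below and depends only on $\g$, $\kappa$ and $q$. If $K$ is large, Lemma \ref{noneuclid} applies to $\sum h_i\one_{A_i}$ and $\sum h_i^*\one_{A_i}$. By symmetry we may assume that, for some $n\le n_0$,
\[
\E\|G\|\ge M/2,\qquad G=(\sqrt n\,h_i)_{i\in S},
\]
where $S$ contains each index independently with probability $1/n$. Put
\[
F_i=\Big\{nh_i^2>\kappa\sum_jh_j^2\Big\},\qquad B_i=F_i\setminus\bigcup_{j\in S\setminus\{i\}}F_j\quad(i\in S).
\]
The $B_i$ are disjoint, and each point lies in at most $n/\kappa$ of the $F_i$. We estimate $R=(\sqrt n\,h_i\one_{\Omega\setminus B_i})_{i\in S}$. Its square function is at most $R_1+R_2$, where
\[
R_1^2=n\sum_{i\in S}h_i^2\one_{\Omega\setminus F_i},\qquad R_2^2=n\sum_{i\in S}h_i^2\one_{F_i\setminus B_i}.
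\]

At each point where $\sum h_j^2>0$, the variable $R_1^2/(\kappa\sum h_j^2)$ is a sum of independent variables with values in $[0,1]$ and has mean at most one. So its exponential has mean at most $e^{e-1}$, and $(\E R_1^q)^{1/q}\le C_q\sqrt\kappa(\sum h_j^2)^{1/2}$. By $q$-concavity, $\E\|R_1\|\le C_q\sqrt\kappa$.

For $R_2$ we decouple. Let $I$ be a uniformly distributed set of indices, independent of $S$, and put
\[
U_I=\Big(n\sum_{i\in S\cap I}h_i^2\one_{F_i}\Big)^{1/2},\qquad O_I=\bigcup_{j\in S\setminus I}F_j .
\]
Then $U_I\one_{O_I}\le R_2$ and $\E_I(U_I\one_{O_I})^2\ge R_2^2/4$, so $R_2\le4\E_IU_I\one_{O_I}$. For fixed $I$, the set $O_I$ is independent of $U_I$ and contains a given point with probability at most $1/\kappa$. Conditioning on $U_I$ and using $q$-concavity, we get
$\E\|R_2\|\le4\kappa^{-1/q}\E\|G\|\le\frac\g2\E\|G\|$.

Now choose $M$ with $C_q\sqrt\kappa+1\le\g M/4$. Then $\E(\|R\|+1)\le\g\E\|G\|$, and we fix $S$ with $\|R\|+1\le\g\|G\|$. The norm $\nu$ of $\sqrt n\sum_{i\in S}h_i\one_{B_i}$ satisfies $\nu\ge\|G\|/2\ge1$. Let $x$ be this function divided by $\nu$. Since $Ph_i=h_i$,
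\[
\|Dx-x\|=\frac{\sqrt n}\nu\Big\|\sum_{i\in S}\one_{B_i}P(h_i\one_{\Omega\setminus B_i})\Big\|\le\frac{2\la\|R\|}\nu\le\e .
\]
Let $(x,y)$ be a norming pair and $f=xy$. At most $N/K$ of the $B_i$ have $f(B_i)>K/N$. If $B$ is their union, (\ref{spread}) gives $f(B)\le\|x\one_B\|\le\sqrt{n_0}\,(4/(cK))^{1/q}$. This is at most $1/4$ when $K$ is large.
\endpf

The point of the next lemma is that $\e_0$ and $c_0$ do not depend on $k$.

\begin{lm}\label{split}
Given $\la$ there are $\e_0>0$ and $0<c_0\le1/(8\la)$ such that for every $k$ there is $N_*\ge1$ with the following property. If $P$ is $(\e_0,N)$-local and $N\ge N_*$, then $P$ has a $(c_0,2^kN)$-system.
\end{lm}
\pf
Put $\g(u)=q^{-1}(u/(4\la))^q$. Choose $0<c_1\le1/8$ with $\la(qc_1)^{1/q}\le\g(1/2)/16$, and let
\[
\e_0=\g(c_1)/8,\qquad c_0=\g(c_1)/(256\la^2).
\]
By symmetry assume that $T=P$. Discard the $B_i$ with $f(B_i)>1/N$, and multiply $x$, $y$ and $f$ by the indicator of the union of the others. Then $\|f\|_1\ge3/4$, and we still have $\|Dx-x\|\le\e_0$, (\ref{rho}) and (\ref{tight}). Apply Proposition \ref{thin} with a small $\eta$, which determines $N_*$. In this proof $o(1)$ refers to $\eta\to0$ with $\la$ and $k$ fixed.

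For sets $I$ and $O$ write
\[
[I,O]=\sup_{|\varphi|,|\varphi'|\le1}\Big|\int D(\varphi x\one_I)\,\varphi'y\one_O\Big| .
\]
This is monotone and subadditive in each variable. We claim that, for $\s\in\Sigma$ and any number $u$,
\begin{equation}\label{flow}
[I,O]=o(1)\qquad\text{if }\ \s-w_0\le u\text{ on }I\ \text{ and }\ \s-w_0\ge u+3\eta\text{ on }O.
\end{equation}
Fix a colouring and a set $G$ as in Proposition \ref{thin}(ii). By (\ref{rho}), we can remove from $G$ a set of $f$-measure at most $8\eta$ so that $|x|\le x_f/\eta$ and $|y|\le y_f/\eta$ on what remains. By (\ref{tight}), replacing $I$ and $O$ by their intersections with this smaller $G$ changes $[I,O]$ by $o(1)$. On $C_j$ we have
\[
x_f=n^{-1/p}e^{\Delta}x_{f^{(j)}},\qquad y_f=n^{-1/p'}e^{-\Delta}y_{f^{(j)}},\qquad\Delta=W(f^{(j)})-W(f).
\]
Here $\Delta\le a(u+\eta)$ on $I\cap G$ and $\Delta\ge a(u+2\eta)$ on $O\cap G$. Since $D$ commutes with each $\one_{C_j}$, (\ref{frames}) gives
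\[
[I\cap G,O\cap G]\le\la\sum_{j=1}^n\|x\one_{I\cap G\cap C_j}\|\,\|y\one_{O\cap G\cap C_j}\|\le16\la\eta^{-2}e^{-\eta a}.
\]
As $a\ge\eta^{-2}$, this proves (\ref{flow}).

By averaging, choose $t\in[-1/2,1/2]$ with $f(\{|w_0-t|\le2\eta\})\le4\eta$. Put $U^-=\{w_0<t-2\eta\}$ and $U^+=\{w_0>t+2\eta\}$. Two consequences of (\ref{flow}) are
\begin{equation}\label{down}
[U^+,U^-]=o(1),
\end{equation}
\begin{equation}\label{across}
[U\cap\{\s=-1\},U\cap\{\s=1\}]=o(1)\qquad(U=U^\pm,\ \s\in\Sigma).
\end{equation}
For (\ref{down}), split both sets according to the value of one $\s\in\Sigma$, and apply (\ref{flow}) with $\s$ or $-\s$ to each of the four pairs. For (\ref{across}), note that $w_0$ oscillates by at most $3/2$ on $U$.

Let $U=U^-$ if $f(U^-)\ge c_1$, and $U=U^+$ otherwise. In the second case $f(U)\ge1/2$ for small $\eta$. Put
\[
z=D(x\one_U),\qquad z^*=D^*(y\one_U),\qquad\xi=\int_U|z-x||y| .
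\]
In the first case, (\ref{down}) and (\ref{tight}) give $\xi\le\e_0+o(1)$. In the second, (\ref{tight}) gives $\xi\le\e_0+\la(qc_1)^{1/q}+o(1)$. So in both cases $\xi\le\g(f(U))/4\le f(U)/4$ for small $\eta$, and therefore
\[
\int_Uxz^*=\int_Uzy\ge\tfrac34f(U).
\]
If $\Gamma_1=U\cap\{|z^*|\ge|y|/2\}$, it follows that
\[
\tfrac14f(U)\le\int_{\Gamma_1}|xz^*|\le\la(qf(\Gamma_1))^{1/q},
\]
that is, $f(\Gamma_1)\ge\g(f(U))$. The part of $U$ where $|z|<|x|/2$ has $f$-measure at most $2\xi$. Hence $\Gamma=\Gamma_1\cap\{|z|\ge|x|/2\}$ satisfies $f(\Gamma)\ge\g(c_1)/2$.

Now we cut. Choose $k$ members of $\Sigma$ one after another, each time applying Proposition \ref{thin}(i) to the indicators of the atoms generated by the previous ones. The resulting atoms $J_\alpha$, $\alpha\in\{-1,1\}^k$, and the sets $B_{i\alpha}=B_i\cap J_\alpha$ satisfy
\begin{equation}\label{even}
\sum_{i,\alpha}|f(B_{i\alpha})-2^{-k}f(B_i)|\le2^k\eta .
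\end{equation}
Put $h_{i\alpha}=P(x\one_{U\cap B_{i\alpha}})$ and $h_{i\alpha}^*=P^*(y\one_{U\cap B_{i\alpha}})$. Both families have norm at most $2\la$. On $B_{i\alpha}$ we have $h_{i\alpha}=D(x\one_{U\cap J_\alpha})$ and $h^*_{i\alpha}=D^*(y\one_{U\cap J_\alpha})$. By (\ref{across}), $[U\cap J_\alpha,U\cap J_{\alpha'}]=o(1)$ whenever $\alpha\ne\alpha'$, so
\[
\sum_{i,\alpha}\int_{U\cap B_{i\alpha}}\big(|z-h_{i\alpha}||y|+|z^*-h_{i\alpha}^*||x|\big)=o(1).
\]
Thus there is $\Gamma'\subset\Gamma$ with $f(\Gamma\setminus\Gamma')=o(1)$ such that $|h_{i\alpha}h_{i\alpha}^*|\ge f/16$ on $\Gamma'\cap B_{i\alpha}$. Divide both families by $2\la$. Since $\mu$ is non-atomic, we can choose $A_{i\alpha}\subset B_{i\alpha}$ with
\[
\int_{A_{i\alpha}}|h_{i\alpha}h^*_{i\alpha}|=\frac1{64\la^2}\min\Big\{f(\Gamma'\cap B_{i\alpha}),\frac1{2^kN}\Big\}.
\]
By (\ref{even}) these integrals add up to at least $(\g(c_1)/2-o(1))/(64\la^2)$, which exceeds $c_0$ for small $\eta$.
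\endpf

\noindent{\bf Proof of Theorem \ref{euclid}: \ }
Take $\e_0$ and $c_0$ from Lemma \ref{split}, and then $K\ge1$ from Lemma \ref{improve} with $c=c_0$ and $\e=\e_0$. Choose $k$ with $2^k\ge2K$, let $N_*$ correspond to $k$, and fix an integer $n\ge KN_*$. All these numbers depend only on $\la$. If $P$ has a $(c_0,N)$-system with $N\ge n$, the two lemmas give it a $(c_0,2N)$-system. Iterating this contradicts (\ref{finite}). So $P$ has no $(c_0,n)$-system.

Suppose that (a) fails with a small number $\eta$ in place of $\eta(\la)$. Then we can choose successively norming pairs $(e_j,y_j)$, $j\le n$, with $e_j\in E$ and
$\int|e_j|\sum_{i<j}|y_i|\le n\eta$.
For $i<j$, the set $\{|e_j|>\sqrt\eta|e_i|\}$ has $e_iy_i$-measure at most $n\sqrt\eta$. By (\ref{tight}),
\[
\big\||e_i|\wedge|e_j|\big\|\le\sqrt\eta+(qn\sqrt\eta)^{1/q}.
\]
Let $A_i$ be the set on which $i$ is the first index maximizing $|e_i|$, and let $u_i=e_i\one_{A_i}$. If $\eta$ is small enough in terms of $\la$ and $n$, then $\|e_i-u_i\|\le1/(4\la n)$ for all $i$.

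Maximize $\prod t_i$ over $t_i\ge0$ subject to $\|\sum t_iu_i\|\le1$. As in Lozanovskii's factorization, the Hahn--Banach theorem gives a unit vector $y\in X^*$ with $t_i\int u_iy=1/n$ for all $i$. Note that $t_i\le2$. Put $h_i=t_ie_i$ and $h_i^*=P^*(y\one_{A_i})$. Then $\|(h_i)\|\le2$, $\|(h_i^*)\|\le2\la$, and
\[
\int_{A_i}h_ih_i^*=t_i\int_{A_i}(Pu_i)y=\frac1n-t_i\int_{A_i}P(e_i-u_i)y\ge\frac1{2n}.
\]
After normalizing the two families and shrinking the $A_i$ we have a $(1/(8\la),n)$-system. Since $c_0\le1/(8\la)$, this is a contradiction, and (a) is proved. By symmetry (a) holds for $E^*$ as well, and we write $\eta$ for a constant that serves for both.

For $e_i\in E$, part (a) and Minkowski's inequality give
\[
\|(e_i)\|\ge\int\Big(\sum e_i^2\Big)^{1/2}y\ge\eta\Big(\sum\|e_i\|^2\Big)^{1/2},
\]
and the same holds in $E^*$. Choose $y_i\in X^*$ with $\|(y_i)\|\le1$ and $\sum\int e_iy_i=\|(e_i)\|$. Then
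\[
\|(e_i)\|=\sum\int e_iP^*y_i\le2\la\eta^{-1}\Big(\sum\|e_i\|^2\Big)^{1/2}.
\]
In a $q$-concave lattice $\|(e_i)\|$ is equivalent to the average of $\|\sum\pm e_i\|$ \cite[Theorem 1.d.6]{lt2}. So the type 2 and cotype 2 constants of $E$ are bounded in terms of $\la$. By Kwapie\'n's theorem \cite{kw} their product bounds the distance from $E$ to Hilbert space, and (b) follows.
\endpf

\section{Non-negative sequences and bases in $X$}\label{cons}

Let $X$ be as in Theorem \ref{close}. Recall that a quasibasis (or Schauder frame) is a sequence $\{x_n,x_n^*\}$ in $X\times X^*$ with $x=\sum x_n^*(x)x_n$ for all $x$. It is proved in \cite{fpt} that, in a separable space with the bounded approximation property, the vectors of a quasibasis can be drawn from any set with dense span. So $X$ has a quasibasis consisting of non-negative functions. For basic sequences the situation is the opposite.

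\begin{co}\label{positive}
For all $\la$ and $K$ there is $n$ such that no $\la$-complemented finite dimensional subspace of $X$ contains a basic sequence of $n$ non-negative functions with basis constant at most $K$. In particular, the finite dimensional sublattices of $X$ have projection constants that tend to infinity with their dimension, and no infinite basic sequence of non-negative functions spans a complemented subspace of $X$.
\end{co}
\pf
Let $x_1,\dots,x_n$ be such a sequence, normalized. By Theorem \ref{euclid}(a), $\|\sum x_i\|\ge\sum\int x_iy\ge\eta(\la)n$. On the other hand, $X$ is uniformly convex, so $\|\sum x_i\|\le Cn^{1/r}$, where $C$ and $r>1$ depend only on $X$ and $K$ \cite{ja}. This bounds $n$. For the last assertion, apply the first to the initial segments of the sequence.
\endpf

Corollary \ref{positive} shows that $X$ is not isomorphic to a Hilbert space, even when $p=2$.

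\begin{co}
Let $Y$ be a complemented subspace of $X$ whose identity is the strong limit of a bounded net of finite rank projections; for instance, let $Y$ have a basis or a finite dimensional decomposition. Then $Y$ is isomorphic to a Hilbert space.
\end{co}
\pf
The ranges of these projections are uniformly complemented in $X$, so they are uniformly Euclidean by Theorem \ref{euclid}(b). Every finite subset of $Y$ is approximately contained in one of them. Hence $Y$ has type 2 and cotype 2, and Kwapie\'n's theorem applies.
\endpf

\begin{thebibliography}{99}

\bibitem{bs} Benyamini, Y.; Sternfeld, Y. Spheres in infinite-dimensional normed spaces are Lipschitz contractible. Proc. Amer. Math. Soc. 88 (1983), 439--445.

\bibitem{ca} Casazza, P. G. Approximation properties. Handbook of the geometry of Banach spaces, Vol. I, 271--316. North-Holland, Amsterdam, 2001.

\bibitem{ck} Casazza, P. G.; Kalton, N. J. Uniqueness of unconditional bases in Banach spaces. Israel J. Math. 103 (1998), 141--175.

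\bibitem{ft} Figiel, T.; Tomczak-Jaegermann, N. Projections onto Hilbertian subspaces of Banach spaces. Israel J. Math. 33 (1979), 155--171.

\bibitem{fo} F\"ollmer, H. Time reversal on Wiener space. Lecture Notes in Math. 1158, 119--129. Springer, Berlin, 1986.

\bibitem{flt} Freeman, D.; Liehr, L.; Taylor, M. A. Structured coordinate systems in $L^p(\mathbb R)$. arXiv:2610.18709.

\bibitem{fpt} Freeman, D.; Powell, A. M.; Taylor, M. A. A Schauder basis for $L_2$ consisting of non-negative functions. Math. Ann. 381 (2021), 181--208.

\bibitem{ja} James, R. C. Super-reflexive spaces with bases. Pacific J. Math. 41 (1972), 409--419.

\bibitem{js} Johnson, W. B.; Schechtman, G. A Schauder basis for $L_1(0,\infty)$ consisting of non-negative functions. Illinois J. Math. 59 (2015), 337--344.

\bibitem{jsz} Johnson, W. B.; Szankowski, A. Hereditary approximation property. Ann. of Math. 176 (2012), 1987--2001.

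\bibitem{ka} Kalton, N. J. Differentials of complex interpolation processes for K\"othe function spaces. Trans. Amer. Math. Soc. 333 (1992), 479--529.

\bibitem{kw} Kwapie\'n, S. Isomorphic characterizations of inner product spaces by orthogonal series with vector valued coefficients. Studia Math. 44 (1972), 583--595.

\bibitem{lt1} Lindenstrauss, J.; Tzafriri, L. Classical Banach spaces. I. Sequence spaces. Springer, Berlin, 1977.

\bibitem{lt2} Lindenstrauss, J.; Tzafriri, L. Classical Banach spaces. II. Function spaces. Springer, Berlin, 1979.

\bibitem{p1} Pisier, G. Holomorphic semi-groups and the geometry of Banach spaces. Ann. of Math. 115 (1982), 375--392.

\bibitem{p2} Pisier, G. Counterexamples to a conjecture of Grothendieck. Acta Math. 151 (1983), 181--208.

\bibitem{ps} Powell, A. M.; Spaeth, A. H. Nonnegativity constraints for structured complete systems. Trans. Amer. Math. Soc. 368 (2016), 5783--5806.

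\bibitem{ry} Revuz, D.; Yor, M. Continuous martingales and Brownian motion. Third edition. Springer, Berlin, 1999.

\bibitem{sza} Szankowski, A. A Banach lattice without the approximation property. Israel J. Math. 24 (1976), 329--337.

\bibitem{szr} Szarek, S. J. A Banach space without a basis which has the bounded approximation property. Acta Math. 159 (1987), 81--98.

\end{thebibliography}
\end{document}
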